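\documentclass[10pt,twoside,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\qedsymbol}{$\blacksquare$}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\fa}{\mathfrak a}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{\textbf{The local inverse problem for incompressible flows and the determination of the viscosity}}
\author{Claude}
\date{Autonomous unpublished manuscript}
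\maketitle

\noindent{\small\textbf{Abstract.} We prove that the smooth variable viscosity in the stationary Stokes system in $\Omega\subset\R^n$, $n\ge2$, is uniquely determined by velocities and tractions measured on an arbitrary nonempty open portion $\Gamma$ of $\partial\Omega$. The same data determine a drift field, an anisotropic drag, and the inaccessible part of the boundary, including immersed obstacles. For the stationary Navier--Stokes equations in dimensions two and three, small perturbations on $\Gamma$ of an unknown nondegenerate flow determine the domain, the viscosity, the flow itself, and the body force up to a gradient. The proofs rest on singular solutions of arbitrarily high order which vanish on $\partial\Omega\setminus\Gamma$.}

\section{Introduction.}

The velocity $u$ and the pressure $p$ of an incompressible fluid in slow steady motion in a domain $\Omega\subset\R^n$ satisfy
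\begin{equation}\label{system}
-\dv(2\mu\,\eps(u))+(b\cdot\nabla)u+Du+\nabla p=0,\qquad \dv u=0\qquad\text{in }\Omega .
\end{equation}
Here $\eps(u)=\frac12(\nabla u+\nabla u^T)$ and $\mu=\mu(x)$ is the viscosity. For $b=0$ and $D=0$ this is the Stokes system. The matrix $D$ describes the drag of a porous medium, and both $b$ and $D$ appear when the Navier--Stokes equations are linearized at a moving flow. The inverse viscosity problem asks whether $\mu$ is determined by the pairs
\[
\big(u,\ (2\mu\,\eps(u)-pI)\nu\big)
\]
of boundary velocities and tractions, $\nu$ being the outer unit normal. In the \emph{local} problem the fluid is driven and observed only through an open portion $\Gamma$ of $\partial\Omega$, and it adheres to the rest of the wall.

With data on the whole boundary, uniqueness for $\mu$ in dimension three is due to Heck, Li and Wang \cite{HLW} for the Stokes system and to Li and Wang \cite{LW} for the Navier--Stokes equations. The planar case was treated by Imanuvilov and Yamamoto \cite{IY} and by Lai, Uhlmann and Wang \cite{LUW}. Local data are known to determine an obstacle in a fluid of known viscosity \cite{ACFKO}, and a constant viscosity together with an interface \cite{JRQY}. To our knowledge, the local problem for a variable viscosity has remained open in every dimension.

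More is known for related equations. The local conductivity problem was solved in the plane by Imanuvilov, Uhlmann and Yamamoto \cite{IUY}, and for smooth coefficients and $n\ge3$ in a recent preprint of OpenAI \cite{O1}. See also \cite{CJLT} for potentials and \cite{O2} for connections. For compressible isotropic elasticity in dimension three, uniqueness from full data is proved in \cite{O3} and \cite{DD}. These results do not apply to \eqref{system}. Although \eqref{system} can be reduced to systems with the Laplacian as principal part, the measurements do not directly give the Cauchy data of the reduced systems.

The present paper goes beyond \cite{HLW,LW,IY,LUW} in three respects.

\noindent (i) The viscosity is determined from an arbitrarily small portion $\Gamma$, in every dimension $n\ge2$, with no smallness or convexity assumption and no prior knowledge of boundary values (Theorem \ref{main}, Corollaries \ref{corS} and \ref{corNS}).

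\noindent (ii) The drift $b$, the full matrix $D$ and the domain are determined at the same time (Theorem \ref{main}). We know of no earlier result recovering $\mu$, $b$ and $D$ together, even from full data.

\noindent (iii) For the Navier--Stokes equations, an unknown interior flow and its driving force are also determined, the latter up to a gradient (Theorem \ref{mainNS}).

Our starting point is the idea of Alessandrini and Gaburro \cite{AG}. They build the singular solutions of \cite{A} in an augmented domain, so that these vanish on $\partial\Omega\setminus\Gamma$, and determine a conductivity at the boundary by letting the pole approach $\Gamma$. We first use such solutions in this way. We then place the pole next to the frontier of the region where two media are known to agree, and let the \emph{order} of the singularity tend to infinity.

From \cite{O1} we borrow the plan of the interior step: a mixed Green kernel is continued near a point where a ball touches that frontier, and is used to transfer solutions from one medium to the other. The comparison of raising and lowering operators on spherical harmonics is also used there, and comes from integral geometry \cite{GK,PSU}. We carry out this plan differently. The kernel is obtained by summing a series of singular solutions, and is continued only up to a fixed small distance from the diagonal. A weighted estimate for its multipole coefficients then shows that the transfer is a differential operator, and incompressibility forces this operator to be the identity. Reductions like Lemma \ref{normal}, and transport equations along complex null directions, appear in \cite{ER,HLW,O3}. Only classical facts of elliptic theory are used without proof.

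Section \ref{results} states the results, for the linear system in subsection \ref{lin} and for the Navier--Stokes equations in subsection \ref{ns}. Section \ref{singular} constructs and studies the singular solutions. The main theorems are proved in section \ref{proofs}.

\section{Main results.}\label{results}

Throughout, $n\ge2$. Products of complex vectors and matrices are bilinear, $(\nabla u)_{ij}=\partial_ju_i$, and $B_r=B_r(0)$.

\begin{definition}
A \emph{medium} $(\Omega,\mu,b,D)$ consists of a bounded connected open set $\Omega\subset\R^n$ with $C^\infty$ boundary, and of a scalar $\mu$, a vector $b$ and an $n\times n$ matrix $D$ with entries in $C^\infty(\overline\Omega;\C)$, such that $\operatorname{Re}\mu>0$ on $\overline\Omega$.
\end{definition}

The boundary need not be connected, so immersed obstacles are allowed.

\begin{definition}\label{share}
Two domains $\Omega_1,\Omega_2$ \emph{share the portion} $\Gamma$ if there is an open ball $\mathcal B$ such that $\Omega_1\cap\mathcal B=\Omega_2\cap\mathcal B$ and $\Gamma=\partial\Omega_1\cap\mathcal B\ne\emptyset$.
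\end{definition}

As in \cite{AG}, $H^{1/2}_{co}(\Gamma)$ denotes the space of $H^{1/2}$ fields on the boundary whose support is contained in $\Gamma$.

\subsection{The linear system.}\label{lin}

For $U=(u,p)$ and $V=(v,q)$ in $H^1(\Omega)^n\times L^2(\Omega)$ let
\begin{equation}\label{form}
\fa(U,V)=\int_\Omega 2\mu\,\eps(u):\eps(v)+\big((b\cdot\nabla)u+Du\big)\cdot v-p\dv v-q\dv u .
\end{equation}
Let $\cL$ be the associated differential operator, so that \eqref{system} reads $\cL U=0$. Its transpose $\cL^t$ has the same form, with coefficients $\mu$, $-b$ and $D^T-(\dv b)I$. The \emph{traction} on $\Gamma$ of a solution $U$ is the functional $g\mapsto\fa(U,(v,0))$ on $H^{1/2}_{co}(\Gamma)$, where $v$ is any $H^1$ extension of $g$.

\begin{definition}
The set $\mathcal C^\Gamma$ of \emph{local Cauchy data} consists of the pairs formed by $u|_{\partial\Omega}$ and the traction on $\Gamma$, as $(u,p)\in H^1(\Omega)^n\times L^2(\Omega)$ ranges over the solutions of \eqref{system} with $u|_{\partial\Omega}\in H^{1/2}_{co}(\Gamma)$.
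\end{definition}

We do not assume that the Dirichlet problem is well posed.

\begin{theorem}[Uniqueness from local data]\label{main}
Let $(\Omega_j,\mu_j,b_j,D_j)$, $j=1,2$, be media whose domains share the portion $\Gamma$. If $\mathcal C_1^\Gamma=\mathcal C_2^\Gamma$, then
\[
\Omega_1=\Omega_2,\qquad \mu_1=\mu_2,\qquad b_1=b_2,\qquad D_1=D_2 .
\]
\end{theorem}

Every nonempty open part of $\partial\Omega$ contains a portion as in Definition \ref{share}, and the data on the larger set determine those on the smaller one. Hence we have the following special cases.

\begin{corollary}\label{corS}
The Cauchy data of the Stokes system on any nonempty open subset of $\partial\Omega$ determine the viscosity in $\Omega$. Likewise, taking $b=0$ and $D=-\omega^2\rho I$, such data at one frequency $\omega>0$ determine the shear modulus $\mu$ and the density $\rho$ of an incompressible elastic body.
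\end{corollary}

\subsection{The Navier--Stokes equations.}\label{ns}

Let $n\in\{2,3\}$, let $\mu>0$, $D$ and $f$ be real and smooth on $\overline\Omega$, and consider
\begin{equation}\label{NS}
-\dv(2\mu\,\eps(u))+(u\cdot\nabla)u+Du+\nabla p=f,\qquad \dv u=0\qquad\text{in }\Omega .
\end{equation}
The linearization at a solution $(u^0,p^0)\in C^\infty(\overline\Omega)$ is \eqref{system} for the medium $(\Omega,\mu,u^0,D+\nabla u^0)$. We call the solution \emph{nondegenerate} if this linear system has no solution with $0\ne u\in H^1_0(\Omega)^n$.

In that case, for every small $g\in H^{1/2}_{co}(\Gamma)$ with $\int_\Gamma g\cdot\nu=0$, there is a solution $(u^g,p^g)$ of \eqref{NS} near $(u^0,p^0)$ with $u^g=u^0+g$ on $\partial\Omega$. It is locally unique up to a constant in the pressure (see subsection \ref{nsproof}).

\begin{definition}
The \emph{local velocity-to-traction map} is
\[
\Lambda^\Gamma(g)=(2\mu\,\eps(u^g)-p^gI)\nu|_\Gamma\in\big(H^{1/2}_{co}(\Gamma)\big)^*/\R\nu .
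\]
\end{definition}

\begin{theorem}[Determination of the flow]\label{mainNS}
Let $\Omega_1,\Omega_2$ be bounded connected smooth domains sharing the portion $\Gamma$. Let $(u_j^0,p_j^0)$ be a nondegenerate solution of \eqref{NS} in $\Omega_j$ with coefficients $\mu_j,D_j,f_j$. If $\Lambda_1^\Gamma(g)=\Lambda_2^\Gamma(g)$ for all small $g$ as above, then
\[
\Omega_1=\Omega_2,\qquad\mu_1=\mu_2,\qquad D_1=D_2,\qquad u_1^0=u_2^0,
\]
and $f_1-f_2=\nabla\phi$ for some $\phi\in C^\infty(\overline\Omega_1)$ which vanishes on $\Gamma$.
\end{theorem}

The last ambiguity cannot be removed, since $\phi$ can be added to the pressure. When $D=0$ and $f=0$, the fluid at rest is nondegenerate by Korn's inequality. This gives the following.

\begin{corollary}\label{corNS}
For the unforced stationary Navier--Stokes equations in dimensions two and three, the tractions on $\Gamma$ produced by small boundary velocities supported in $\Gamma$ determine the viscosity and the domain.
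\end{corollary}

\begin{remark}
These are uniqueness results for $C^\infty$ coefficients. We do not address stability or lower regularity.
\end{remark}

\section{Singular solutions vanishing on the inaccessible boundary.}\label{singular}

\subsection{Systems of Laplace type.}

A system is \emph{of Laplace type} if it has the form $Q=\Delta+\sum_jA_Q^j\partial_j+A_Q^0$ with smooth square matrix coefficients. We write $\zeta\cdot A_Q=\sum_j\zeta_jA_Q^j$.

We recall the propagation of smallness for such systems, a classical consequence of the Carleman estimates for $\Delta$ (cf.\ \cite[Section 17.2]{H}). If $O$ is a bounded connected open set, $O'\Subset O$, and $B\subset O$ is a ball, then the solutions of $QW=0$ in $O$ satisfy
\begin{equation}\label{three}
\sup_{O'}|W|\le C\big(\sup_B|W|\big)^{\vartheta}\big(\sup_O|W|\big)^{1-\vartheta}.
\end{equation}
Here $C$ and $\vartheta\in(0,1)$ depend only on the three sets and on a bound for the coefficients. In particular, unique continuation from open sets holds.

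\begin{lemma}\label{normal}
Put $\ell=\nabla\mu/\mu$, $\ell'=\ell-b/\mu$ and
\[
\pi=p/\mu-(\ell+\ell')\cdot u,\qquad H=-D/\mu-(\nabla(\ell+\ell'))^T-\ell\otimes(\ell+\ell').
\]
Then \eqref{system} is equivalent to
\begin{equation}\label{N}
\Delta u-\nabla\pi-\pi\ell+(\nabla u-\nabla u^T)\ell'+Hu=0,\qquad\dv u=0 .
\end{equation}
The pairs $(u,\pi)$ and $(u,p)$ solve systems of Laplace type whose coefficients depend locally on $\mu,b,D$. Moreover, if
\begin{equation}\label{Q}
Q(w,\varphi):=\big(\Delta w+\ell\dv w+(\nabla w-\nabla w^T)\ell'+H(w+\nabla\varphi),\ \Delta\varphi+\dv w\big)=0,
\end{equation}
then $(u,\pi)=(w+\nabla\varphi,-\dv w)$ solves \eqref{N}.
\end{lemma}

\begin{proof}
Divide the first equation of \eqref{system} by $-\mu$ and use $\nabla u^Ta=\nabla(a\cdot u)-\nabla a^Tu$ with $a=\ell+\ell'$. This gives \eqref{N}. The divergence of \eqref{N} expresses $\Delta\pi+\ell'\cdot\Delta u$ through derivatives of $(u,\pi)$ of order at most one, and \eqref{N} itself does so for $\Delta u$. Thus $(u,\pi)$ solves a system of Laplace type. So does $(u,p)$, which is obtained from it by a smooth invertible matrix. The last assertion follows by substitution, since $\pi=\Delta\varphi$.
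\end{proof}

A system of Laplace type on $\R^n$, acting on $\C^d$-valued functions, will be called \emph{small} if its coefficients are supported in $B_4$ and have $C^2$ norm at most $\eps_0$. The constant $\eps_0=\eps_0(n,d)$ is fixed in the next proof. Any system of Laplace type near $0$ agrees on $B_3$ with a small one after a sufficiently strong dilation. Dilations will always act on the independent variable only.

Let $\cH_k$ be the space of $\C^d$-valued homogeneous harmonic polynomials of degree $k$, with the norm $\|\cdot\|$ of $L^2(S^{n-1})$. For $k\in\mathbb Z$ let $X_k$ be the space with norm
\[
\|u\|_k^2=\int_{\R^n}|u|^2|x|^{-2k-1-n}\,dx .
\]
Such weights are classical in unique continuation, see e.g.\ \cite{JK}. We write $Q_y$ for $Q$ with its coefficients evaluated at $y+x$.

\begin{lemma}\label{basis}
Let $Q$ be small and $y\in B_1$. For $k\in\mathbb Z$ and $|x|^2f\in X_k$, the equation $Q_yu=f$ in $\R^n\setminus\{0\}$ has a unique solution $u\in X_k$, and
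\begin{equation}\label{carleman}
(1+|k|)\|u\|_k+\||x|\nabla u\|_k\le C\||x|^2Q_yu\|_k .
\end{equation}
Moreover, there is a linear map $J_y$ from $\bigoplus_{k\ge0}\cH_k$ to the solutions of $QW=0$ in $\R^n$, with $J_yh(x)$ smooth in $(x,y)$, which has the following properties.

\noindent{\rm(a)} For $h\in\cH_k$ and $r\le2$,
\[
J_yh(x)=h(x-y)+O(|x-y|^{k+1}),\qquad\|J_yh\|_{L^2(B_r(y))}\le Cr^{k+n/2}\|h\| .
\]
{\rm(b)} Every solution $W$ in $B_r(y)$, $r\le2$, equals $\sum_kJ_yh_k$ in $C^\infty(B_r(y))$. Here $h_k\in\cH_k$ is a linear function of the $k$-jet of $W$ at $y$ which depends smoothly on $y$, and
\[
\|h_k\|\le C_{r,r'}\,(r')^{-k}\sup_{B_r(y)}|W|\qquad\text{for every }r'<r .
\]
{\rm(c)} We have $\partial_{y_j}J_yh=-J_y\partial_jh+J_yR_j(y)h$, where $R_j(y)$ maps each $\cH_k$ into itself and $\|R_j\|+\|\nabla_yR_j\|\le C$.

All constants are independent of $k$ and $y$.
\end{lemma}

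\begin{proof}
Take the Mellin transform in $|x|$ and expand in spherical harmonics. On those of degree $l$, the operator $|x|^2\Delta$ on $X_k$ becomes multiplication by $(z-l)(z+l+n-2)$, where $\operatorname{Re}z=k+\frac12$. Both factors have modulus at least $\frac12$, and the larger has modulus at least $c(1+|z|+l)$. This proves the first assertion for $\Delta$. For $Q_y$ it follows by a Neumann series if $\eps_0$ is small. For the uniqueness, note that a solution $u\in X_k$ has $|x|\nabla u\in X_k$, by interior estimates on dyadic annuli. If $k\ge0$, then $u$ is $H^1$ near $0$, and the equation holds across $0$ because a point has zero capacity.

For $h\in\cH_k$ we have $\||x|^2Q_yh\|_k\le C\eps_0(1+k)\|h\|$. Let $u\in X_k$ solve $Q_yu=-Q_yh$, and set
\[
v[h]=h+u,\qquad J_yh(x)=v[h](x-y).
\]
Then $\|u\|_k\le C\eps_0\|h\|$. The function $u$ is smooth and lies in $X_k$, so it is $O(|x|^{k+1})$. It depends smoothly on $y$ because $Q_y$ does. This proves (a).

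We next observe:
\begin{equation}\label{liouville}
\begin{gathered}
\text{if }k\ge0,\ Q_yW=0\text{ in }\R^n\text{ and }W\in X_{k-1}+X_k,\text{ then}\\
W=v[h]\text{ with }h\in\cH_k,\quad\|h\|\le C\|W\|_{X_{k-1}+X_k}.
\end{gathered}
\end{equation}
Indeed, $W=O(|x|^k)$ at $0$, and its Taylor term $h$ of degree $k$ is harmonic. The solution $W-v[h]$ belongs to $X_k$ both near $0$ and near infinity, so it vanishes. The bound follows by taking the $X_k$ norm of $h=W-u$ over $1<|x|<2$ and absorbing $C\eps_0\|h\|$.

For (b), translate $y$ to $0$ and take $\chi\in C_c^\infty(B_r)$ equal to $1$ on $B_{r'}$. Put $u_{-1}=\chi W$, and for $k\ge0$ let $u_k\in X_k$ solve $Q_yu_k=Q_y(\chi W)$. By \eqref{carleman}, $\|u_k\|_k\le C_{r,r'}(r')^{-k}\sup|W|$. By \eqref{liouville}, $u_{k-1}-u_k=v[h_k]$, with the stated bound for $h_k$. Thus
\[
W-\sum_{i\le k}v[h_i]=u_k\qquad\text{in }B_{r'} .
\]
The right side tends to $0$ in $L^2(B_{r''})$ for $r''<r'$, and it is $O(|x|^{k+1})$. Hence the series converges, and $h_k$ is the Taylor term of degree $k$ of $W-\sum_{i<k}v[h_i]$. This proves (b).

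For (c), let $h\in\cH_k$ and
\[
W_1=\partial_{y_j}v[h]\in X_k,\qquad W_2=\partial_{x_j}v[h]-v[\partial_jh]\in X_{k-1}.
\]
Both solve $Q_yW_i=f$ with $f=-(\partial_{y_j}Q_y)v[h]$. Since $f$ is supported in $B_5$, we have $\||x|^2f\|_k+\||x|^2f\|_{k-1}\le C(1+k)\|h\|$. So \eqref{carleman} and \eqref{liouville} give $W_1-W_2=v[R_jh]$ with $\|R_jh\|\le C\|h\|$, which is the identity in (c). Differentiating the two equations in $y$ and using \eqref{carleman} again gives $\|\nabla_yW_1\|_k+\|\nabla_yW_2\|_{k-1}\le C\|h\|$. The bound for $\nabla_yR_j$ now follows from \eqref{liouville} and
\[
v[(\nabla_yR_j)h]=\nabla_y(W_1-W_2)-(\nabla_yv)[R_jh].\qedhere
\]
\end{proof}

\subsection{The augmented domain.}\label{augmented}

Consider two media sharing $\Gamma$. Choose a small ball $B^0\Subset\mathcal B$ centred on $\Gamma$ such that $E_0=B^0\setminus\overline\Omega_1$ is connected, and a closed ball $Z\subset E_0$. Following \cite{AG}, we enlarge the domains across $\Gamma$:
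\[
\widetilde\Omega_j=\Omega_j\cup B^0,\qquad\cO=(\widetilde\Omega_1\cap\widetilde\Omega_2)\setminus Z,\qquad \mathcal X_j=H^1_0(\widetilde\Omega_j)^n\times L^2(\widetilde\Omega_j).
\]
Extend the coefficients to smooth bounded functions on $\widetilde\Omega_j$ with $\inf\operatorname{Re}\mu_j>0$. The velocity of an element of $\mathcal X_j$ has a trace on $\partial\Omega_j$ supported in $\overline{B^0}\cap\Gamma$.

\begin{lemma}\label{invert}
There is a finite rank operator $\cR$, with smooth kernel supported in $Z\times Z$, such that $\cL_j+\cR:\mathcal X_j\to\mathcal X_j^*$ is invertible for $j=1,2$.
\end{lemma}

\begin{proof}
The domain $\widetilde\Omega_j$ is a union of two overlapping smooth domains, so the divergence maps $H^1_0(\widetilde\Omega_j)^n$ onto the $L^2$ functions of mean zero \cite[Chapter III]{G}. Together with Korn's inequality, this shows that for $b=0$ and $D=0$ the kernel and cokernel of $\cL_j$ are given by the constant pressures. The other terms are compact, so $\cL_j$ is Fredholm of index zero.

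Let $U_i$ and $V_i$ be bases of the kernels of $\cL_j$ and $\cL_j^t$. By unique continuation there are test fields $\phi_i$ and $\phi_i'$, supported in $Z$, dual to the $U_i$ and to the $V_i$ respectively. Put $\cR_jU=\sum_i\langle U,\phi_i\rangle\phi_i'$. If $(\cL_j+\cR_j)U=0$, pairing with $V_i$ gives $\langle U,\phi_i\rangle=0$, and then $U=0$. So $\cL_j+\cR_j$ is invertible. By the analytic Fredholm theorem, $\cR=(1-t)\cR_1+t\cR_2$ works for both $j$ for all $t$ outside a discrete set.
\end{proof}

Let $G_j(x,y)$ be the $(n+1)\times(n+1)$ Schwartz kernel of $(\cL_j+\cR)^{-1}$. Since $\cL_j$ is elliptic in the sense of Douglis and Nirenberg, this inverse is a classical pseudodifferential operator in the interior \cite[Chapters 18, 19]{H}. We use the following standard consequences.

Off the diagonal $G_j$ is smooth. For $x,y\notin Z$ its columns solve $\cL_jU=0$ in $x$, and its rows solve $\cL_j^tV=0$ in $y$. Let $G^u_j$ and $G^p_j$ be the velocity and pressure parts of the first $n$ columns. For $|\alpha|\ge1$ we have, locally uniformly,
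\begin{equation}\label{greenbound}
|\partial_x^\beta\partial_y^\alpha G^u_j|\le C|x-y|^{2-n-|\alpha|-|\beta|},\qquad|\partial_y^\alpha G^p_j|\le C|x-y|^{1-n-|\alpha|}.
\end{equation}
Furthermore, as $\tau\to0$,
\begin{equation}\label{greenlimit}
\tau^{n-2+|\alpha|}(\partial_y^\alpha G^u_j)(x^0+\tau x,x^0+\tau y)\to\mu_j(x^0)^{-1}\partial_y^\alpha\Phi(x-y)
\end{equation}
in $C^\infty$ off the diagonal. Here $\Phi$ is the Stokeslet, whose symbol is $|\xi|^{-2}I-|\xi|^{-4}\xi\otimes\xi$.

A \emph{singular solution with pole} $a\in\widetilde\Omega_j\setminus Z$ is a finite linear combination $S$ of columns of the matrices $\partial_y^\alpha G_j(\cdot,a)$. If $\chi\in C_c^\infty(\widetilde\Omega_j\setminus Z)$ equals $1$ near $a$, then
\begin{equation}\label{exterior}
(1-\chi)S=-(\cL_j+\cR)^{-1}[\cL_j,\chi]S\in\mathcal X_j .
\end{equation}
Thus the velocity of $S$ vanishes on $\partial\Omega_j\setminus\Gamma$, and away from the pole $S$ is controlled by its values on any annulus around the pole. The same statements hold for $\cL_j^t$, whose Green's matrix is $G_j(y,x)^T$.

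\subsection{The mixed kernel.}

From now on $B^*$ denotes the ball $\{x:x_n>|x|^2\}$.

\begin{theorem}\label{kernel}
Let $0\in\cO$, and let $B\subset\cO$ be an open ball with $0\in\partial B$ and inner normal $e_n$ at $0$. Suppose that $\cL_1=\cL_2$ in $B$ and that $G_1=G_2$ on $B\times B$ off the diagonal. Let $0<\kappa<1$. For every sufficiently small $\delta>0$ there is a smooth matrix function $K$ on
\[
\{(x,y)\in B_{4\delta}\times B_{4\delta}:\ |x-y|>\kappa\delta\}
\]
whose columns solve $\cL_2U=0$ in $x$, whose rows solve $\cL_1^tV=0$ in $y$, and which equals $G_1$ when $x\in\delta B^*$.
\end{theorem}

\begin{proof}
Let $P_j$ and $P_j'$ be the systems of Laplace type which Lemma \ref{normal} associates with $\cL_j$ and $\cL_j^t$. After a dilation we may assume that $B_4\subset\cO$, that $B^*\subset B$, and that these four systems agree on $B_3$ with small ones.

Let $a$ be one of the points $\delta a_i$, where $a_0=6e_n$ and $a_i=6e_n+e_i$ for $1\le i\le n-1$. For small $\delta$ we have $B_\delta(a)\subset B^*$, and $B_{r/2}(a+2re_n)\subset B^*$ for $\delta\le r\le\frac13$.

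\emph{Step 1. A sequence of singular solutions.} For $x\ne a$, the rows of $G_2(x,\cdot)$ solve the system $P_1'$ near $a$. Expand them at $a$ by Lemma \ref{basis}(b) for $P_1'$, and let $S_k(x)$ be the column of their coefficients in $\cH_k$. These depend only on the $k$-jet at $a$. Hence the coordinates of $S_k$ in an orthonormal basis of $\cH_k$ are singular solutions for $\cL_2$ with pole $a$. Their number grows polynomially in $k$. For a set $A$ write
\[
[A]=\limsup_{k\to\infty}\big(\sup_A|S_k|\big)^{1/k},\qquad\text{and let}\quad A_r=\{r\le|x-a|\le1\}.
\]
For $x\in A_\delta$ the rows of $G_2(x,\cdot)$ solve $P_1'$ in $B_\delta(a)$. For $x\in A_r\cap B^*$ they agree near $a$ with the rows of $G_1(x,\cdot)$, which solve $P_1'$ in $B_r(a)$. So Lemma \ref{basis}(b) gives
\begin{equation}\label{known}
[A_\delta]\le1/\delta,\qquad[A_r\cap B^*]\le1/r .
\end{equation}

\emph{Step 2. Almost optimal decay.} Let $\delta\le r\le\frac13$. Apply \eqref{three} for $P_2$ in the annulus $r<|x-a|<3r$ with the ball $B_{r/2}(a+2re_n)$. Then apply \eqref{exterior} with $\nabla\chi$ supported in $\frac32r<|x-a|<2r$, and interior estimates. We obtain
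\[
[A_{2r}]\le r^{-\vartheta}[A_r]^{1-\vartheta},
\]
where, by scaling, $\vartheta$ is independent of $r$ and $\delta$. So $m(r)=r[A_r]$ satisfies $m(\delta)\le1$ and $m(2r)\le2m(r)^{1-\vartheta}$. By induction $m\le2^{1/\vartheta}$ at the radii $2^i\delta\le\frac13$. Hence $[A_{1/4}]\le C_1$, with $C_1$ independent of $\delta$.

Fix $\eta\in(0,1)$ and take $\delta$ so small that $\delta^{-\eta}\ge C_1$. Let $\delta'>\delta$. Let $\chi$ be supported in $\delta<|x-a|<1$ and equal to $1$ for $\delta'\le|x-a|\le\frac12$. Apply \eqref{carleman} for $P_2$, centred at $a$ and with index $-\lfloor(1-\eta)k\rfloor$, to $\chi S_k$. The upper limit of the $k$-th root of the right side is at most $\max\{(\delta')^{1-\eta}/\delta,C_1\}$. Using interior estimates and letting $\delta'\downarrow\delta$, we find
\[
[\{r\le|x-a|\le r'\}]\le\delta^{-\eta}r^{\eta-1}\qquad\text{for }\delta<r<r'<\tfrac12 .
\]
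By Lemma \ref{basis}(a), the series $K_a(x,y)=\sum_k(J_aS_k(x))(y)$ therefore converges, locally with all derivatives, in the set
\begin{equation}\label{domain}
\delta<|x-a|<\tfrac12,\qquad|y-a|<\delta^\eta|x-a|^{1-\eta}.
\end{equation}

\emph{Step 3. Properties of the sum.} The columns of $K_a$ solve $\cL_2U=0$ in $x$, and $K_a=G_1$ for $x\in B^*$. We have $K_a=G_2$ for $y$ near $a$. The same then holds for $y\in B^*$, by unique continuation for $P_1'$ in an intersection of two balls.

Apply $\cL_1^t$ in $y$ to the rows of $K_a$. For fixed $y$, the result solves $\cL_2U=0$ in $x$ in a spherical shell, and vanishes on the nonempty part of the shell which lies in $B^*$. So it vanishes identically.

Exchanging the roles of the variables, and expanding $G_1(\cdot,y)$ with respect to $P_2$, we get a kernel $K_a'$ with the same properties on the set \eqref{domain} with $x$ and $y$ interchanged.

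\emph{Step 4. Gluing.} Take $\delta$ as the unit of length. The map $x\mapsto(|x-a_i|)_{0\le i<n}$ is injective on $\overline B_4$. By compactness there is $\kappa'\in(0,1)$ such that
\[
\max_i\big||x-a_i|-|y-a_i|\big|>\kappa'\qquad\text{for }x,y\in\overline B_4,\ |x-y|\ge\kappa .
\]
Choose $\eta$ above so that $s^{1-\eta}>s-\kappa'$ for $1\le s\le40$. For $x\in B_4$, the kernels $K_{a_i}(x,\cdot)$ and $K_{a_i}'(x,\cdot)$ are then defined respectively on
\[
\{y:|y-a_i|<|x-a_i|-\kappa'\}\quad\text{and}\quad\{y\in B_{30}:|y-a_i|>|x-a_i|+\kappa'\}.
\]
These $2n$ sets cover $\{y\in B_4:|y-x|\ge\kappa\}$.

The intersection of two of them is connected. Indeed it is convex, or a ball minus a closed ball, or $B_{30}$ minus two closed balls contained in $B_{20}$. If it contains a point of $B_4$, it also contains the mirror image of that point in the plane $y_n=6$. For small $\delta$ this image lies in $\delta^{-1}B^*$, where both kernels equal $G_2(x,\cdot)$. By unique continuation they agree on the whole intersection. So the kernels patch together to give $K$.
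\end{proof}

\subsection{The order of the singularity.}

The kernel $K$ will define an operator of short range between solutions. We show that such an operator is differential.

\begin{theorem}\label{order}
There is $\kappa_0=\kappa_0(n)\in(0,\frac12)$ with the following property. Let $Q$ be a small system and $P$ a system of Laplace type on $\overline B_1$. Let $T$ be a linear map from the solutions of $QW=0$ in $B_2$ to the solutions of $PU=0$ in $B_1$, such that for all $\alpha$
\begin{equation}\label{range}
|\partial^\alpha TW(y)|\le C_\alpha\sup_{B_{\kappa_0}(y)}|W|,\qquad y\in B_1 .
\end{equation}
Suppose that $TW(y)=0$ whenever $y\in B^*$, $W(y)=0$ and $\nabla W(y)=0$. Then, in a ball $Y$ centred at $0$,
\[
TW=\sum_jC^j\partial_jW+C^0W
\]
with smooth matrices $C^j,C^0$. For $\zeta\in\C^n$ with $\zeta\cdot\zeta=0$, the symbol $c=\sum_j\zeta_jC^j$ satisfies
\begin{equation}\label{transport}
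2\zeta\cdot\nabla c+(\zeta\cdot A_P)c-c\,(\zeta\cdot A_Q)=0\qquad\text{in }Y .
\end{equation}
\end{theorem}

The proof requires two lemmas. Let $\Sigma=\{\zeta\in\C^n:\zeta\cdot\zeta=0,\ |\zeta|=1\}$, with its $O(n)$-invariant probability measure. Let $\cZ_k\subset L^2(\Sigma)$ consist of the restrictions of the homogeneous polynomials of degree $k$ in $\zeta$. Restriction identifies the scalar harmonic polynomials of degree $k$ with $\cZ_k$, which is thus irreducible under $O(n)$. The measure is invariant under $\zeta\mapsto e^{it}\zeta$, so the spaces $\cZ_k$ are mutually orthogonal. Let $\Pi$ be the orthogonal projection onto their sum. For functions of $\zeta$ we write $|\cdot|_\Sigma$ for the $L^2(\Sigma)$ norm.

\begin{lemma}\label{algebra}
Let $k\ge2$, $a=k+\frac n2-1$ and $v\in\cZ_k^n$. Then
\[
|v|_\Sigma^2=(k+n-2)|(1-\Pi)\bar\zeta\cdot v|_\Sigma^2+|\Pi\bar\zeta\cdot v|_\Sigma^2+\frac{k+n-2}{a}|\zeta\cdot v|_\Sigma^2 .
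\]
\end{lemma}

\begin{proof}
On harmonic polynomials use the Fischer product $(\cdot,\cdot)$, for which $\partial_j$ is adjoint to $x_j$. By Schur's lemma, $|h|_\Sigma^2=m_k(h,h)$ in degree $k$, for some $m_k>0$. Multiplication by $\zeta_j$ corresponds to $M_jh=x_jh-|x|^2\partial_jh/(2a)$, and
\[
(M_jh,M_ih')=(\partial_iM_jh,h')=\delta_{ij}(h,h')+(\partial_ih,\partial_jh')-a^{-1}(\partial_jh,\partial_ih').
\]
Sum this over $i=j$, and use $|\zeta|=1$ and $\sum_j(\partial_jh,\partial_jh)=k(h,h)$. This gives
\[
\frac{m_{k+1}}{m_k}=\frac{a}{(a+1)(k+n-2)} .
\]
Put $I_0=\sum_j(v_j,v_j)$, $I_1=(\dv v,\dv v)$ and $I_2=\sum_{i,j}(\partial_iv_j,\partial_jv_i)$. Then $|v|^2_\Sigma=m_kI_0$ and
\begin{align*}
|\zeta\cdot v|_\Sigma^2&=m_{k+1}\sum_{i,j}(M_jv_j,M_iv_i)=m_{k+1}(I_0+I_2-I_1/a),\\
|\bar\zeta\cdot v|_\Sigma^2&=m_{k+1}\sum_{i,j}(M_jv_i,M_iv_j)=m_{k+1}(I_0+I_1-I_2/a).
\end{align*}
By adjointness $\Pi\bar\zeta\cdot v=(m_k/m_{k-1})\dv v$, so $|\Pi\bar\zeta\cdot v|^2_\Sigma=m_k^2I_1/m_{k-1}$. Eliminating $I_2$, we get
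\[
|\bar\zeta\cdot v|_\Sigma^2+\frac1a|\zeta\cdot v|_\Sigma^2=\frac{|v|_\Sigma^2+(k+n-3)|\Pi\bar\zeta\cdot v|_\Sigma^2}{k+n-2},
\]
which is the assertion.
\end{proof}

\begin{lemma}\label{sequence}
There is $\kappa_1=\kappa_1(n)\in(0,1)$ with the following property. Let $c_k$, $k\ge2$, be smooth functions on $B_1$ whose values are matrices of a fixed size with entries in $\cZ_k$. Suppose that $c_k=0$ in $B^*$ and that, for some $C_0$,
\begin{gather}
|\zeta\cdot\nabla c_k+\tfrac12\Delta c_{k+1}|_\Sigma\le C_0\big(|c_k|_\Sigma+|c_{k+1}|_\Sigma+|\nabla c_{k+1}|_\Sigma\big),\label{rec}\\
|c_k|_\Sigma+|\nabla c_k|_\Sigma+|\nabla^2c_k|_\Sigma\le C_0\kappa_1^k/k! .\label{size}
\end{gather}
Then all but finitely many $c_k$ vanish in a fixed neighbourhood of $0$.
\end{lemma}

\begin{proof}
In this proof $C$ denotes constants which depend only on $n$.

\emph{Step 1. The weights.} Let $t(y)=\frac1{64}+y_n-2|y|^2$ and $\mathcal K=\{y\notin B^*:t(y)\ge0\}$. On $\mathcal K$ we have $t\le\frac1{64}-|y|^2$. Hence $|y|\le\frac18$ and $\frac12\le|\nabla t|\le\frac32$ there.

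Let $M\ge200$ be a constant to be chosen. For $s\ge1$ and $t\ge0$ define $\psi=\psi^s(t)\ge0$ by
\begin{equation}\label{psi}
1-e^{-\psi}+\log(1+\psi/s)=Mt .
\end{equation}
Put
\[
\lambda=\psi'=\frac{M}{e^{-\psi}+(\psi+s)^{-1}},\qquad\theta=\frac{e^{-\psi}+(\psi+s)^{-2}}{e^{-\psi}+(\psi+s)^{-1}},\qquad r=M^{-2}e^{-\psi}.
\]
Both $e^{-\psi}$ and $(\psi+s)^{-1}$ are at most $1$, and their derivatives in $\psi$ are bounded by multiples of themselves. It follows that
\begin{equation}\label{psiprop}
\begin{gathered}
\psi''=\theta\lambda^2,\qquad\theta\le1,\qquad\lambda\ge M/2,\qquad r\lambda+\lambda^{-1}\le3\theta/M,\\
|\theta'|\le C\lambda\theta,\qquad|\psi^{(j)}|\le C_j\lambda^j\quad(j\ge1).
\end{gathered}
\end{equation}

Fix a smooth $\phi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Given $s$, let $s_k=1+(s-1)\phi(\eta\log k)$ with $0<\eta<1$. Let $\psi_k,\lambda_k,\theta_k,r_k$ be the above functions with parameter $s_k$, evaluated at $t(y)$. Define
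\[
w_k=k!\,M^{2k}e^{k\psi_k},\qquad g_k=\nabla\log w_k=k\lambda_k\nabla t,
\]
\[
\beta_k=\frac{w_{k-1}}{2w_k}=\frac{r_k}{2k}\,e^{-(k-1)(\psi_k-\psi_{k-1})}.
\]
The first and second differences of $\psi_k$ in $k$ are $O(\eta/k)$ and $O(\eta/k^2)$ in every $C^j$ norm on $\mathcal K$, with constants depending on $s$ and $M$. Take $\eta$ small in terms of $s$ and $M$. Then, on $\mathcal K$ and for $k\ge3$, each of $\lambda_k,\theta_k,r_k$ changes by at most a factor $2$ from $k$ to $k+1$, and
\begin{equation}\label{beta}
\beta_k\le r_k/k,\qquad\beta_{k+1}^2\le(1-1/k)\beta_k^2 .
\end{equation}
Moreover, for $|\alpha|\le6$,
\begin{equation}\label{symbols}
\begin{gathered}
|\partial^\alpha\beta_k|\le C\beta_k\lambda_k^{|\alpha|},\qquad|\partial^\alpha g_k|\le Ck\lambda_k^{1+|\alpha|},\\
|\partial^\alpha(g_{k+1}-g_k)|\le C\lambda_k^{1+|\alpha|}.
\end{gathered}
\end{equation}

\emph{Step 2. A weighted estimate.} Let $k_0\ge4$. Let $u_k$ be smooth functions supported in $\mathcal K\cap\{t>0\}$, with entries in $\cZ_k$. Assume that $u_k=0$ for $k<k_0$ and that the $C^2$ norms of the $u_k$ decay exponentially. Write $\nabla_k^\pm=\nabla\pm g_k$, and let $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\R^n\times\Sigma)$. Set
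\begin{align*}
f_k&=\zeta\cdot\nabla_k^-u_k+\beta_{k+1}(\nabla_{k+1}^-)^2u_{k+1},\\
N_k&=|\nabla u_k|_\Sigma^2+k^2\lambda_k^2|u_k|_\Sigma^2,\qquad\cS=\sum_k\frac1k\int\theta_kN_k\,dy .
\end{align*}
We claim that, if $M$ and $k_0$ are large in terms of $n$,
\begin{equation}\label{key}
\cS\le C\sum_{k\ge k_0-1}\|f_k\|^2 .
\end{equation}

Call a sequence of terms \emph{negligible} if the sum of their absolute values is at most $C\cS/M$. By \eqref{psiprop} and \eqref{beta}, this applies to
\[
\int\beta_k\lambda_kN_k,\qquad\int k\beta_k^2\lambda_k^2N_k,\qquad\int k\lambda_k|u_k|_\Sigma^2 .
\]
We compare $\sum\|f_k\|^2$ with $\sum\|\tilde f_k\|^2$, where
\[
\tilde f_k=-\Pi\bar\zeta\cdot\nabla_{k+1}^+u_{k+1}+\beta_{k+1}(\nabla_k^+)^2u_k .
\]
There are three kinds of terms.

First, consider the mixed terms. The projection $\Pi$ may be dropped from that of $\|\tilde f_k\|^2$, because the other factor has entries in $\cZ_k$. So the mixed terms of $\|f_k\|^2$ and $\|\tilde f_k\|^2$ differ by
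\[
2\operatorname{Re}\big\langle\big[(\nabla_{k+1}^+)^2\beta_{k+1}\,\zeta\cdot\nabla_k^--\zeta\cdot\nabla_{k+1}^-\,\beta_{k+1}(\nabla_k^+)^2\big]u_k,\,u_{k+1}\big\rangle .
\]
The two products have the same factors, apart from their order and the indices of $g$. Hence every surviving term contains a derivative of a coefficient or a factor $g_{k+1}-g_k$. By \eqref{symbols}, the bracket equals $\sum_{|\alpha|\le2}a_\alpha\partial^\alpha$ with
\[
|a_\alpha|+\lambda_k^{-1}|\nabla a_\alpha|\le C\beta_{k+1}\lambda_k(k\lambda_k)^{2-|\alpha|}.
\]
After one integration by parts, the difference is bounded by $C\int\beta_{k+1}\lambda_k(N_k+N_{k+1})$. It is negligible.

Second, omitting the index $k$,
\[
\|\beta(\nabla^-)^2u\|^2-\|\beta(\nabla^+)^2u\|^2=\big\langle\big[(\nabla^+)^2\beta^2(\nabla^-)^2-(\nabla^-)^2\beta^2(\nabla^+)^2\big]u,u\big\rangle .
\]
For the same reason, this bracket equals $\sum_{|\alpha|\le3}a_\alpha\partial^\alpha$ with $|a_\alpha|+\lambda^{-1}|\nabla a_\alpha|\le C\beta^2\lambda(k\lambda)^{3-|\alpha|}$. It is scalar, real and formally symmetric, so its part of order three vanishes. The expression is therefore bounded by $C\int k\beta^2\lambda^2N$, and is negligible. By \eqref{beta} we conclude that, up to negligible terms,
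\[
\|\beta_k(\nabla_k^-)^2u_k\|^2-\|\beta_{k+1}(\nabla_k^+)^2u_k\|^2\ge\frac1k\|\beta_k(\nabla_k^-)^2u_k\|^2 .
\]

Third, since $\nabla^2t=-4I$, we have $(\nabla g_k)\zeta\cdot\bar\zeta=k^{-1}\theta_k|\zeta\cdot g_k|^2-4k\lambda_k$. Integration by parts thus gives
\begin{equation}\label{first}
\|\zeta\cdot\nabla_k^-u_k\|^2=\|\bar\zeta\cdot\nabla_k^+u_k\|^2+\frac2k\|\theta_k^{1/2}(\zeta\cdot g_k)u_k\|^2-8\int k\lambda_k|u_k|_\Sigma^2 .
\end{equation}

Adding the three comparisons and discarding $\sum\|\tilde f_k\|^2\ge0$, we obtain
\begin{equation}\label{positive}
\mathcal P\le\sum\|f_k\|^2+C\cS/M,
\end{equation}
where
\[
\mathcal P=\sum_k\Big(\|(1-\Pi)\bar\zeta\cdot\nabla_k^+u_k\|^2+\frac1k\|\theta_k^{1/2}(\zeta\cdot g_k)u_k\|^2+\frac1k\|\beta_k(\nabla_k^-)^2u_k\|^2\Big).
\]

It remains to bound $\cS$ by $\mathcal P$. The definition of $f_k$ gives
\[
\sum_kk^{-1}\|\zeta\cdot\nabla_k^-u_k\|^2\le C\Big(\sum\|f_k\|^2+\mathcal P\Big).
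\]
Apply Lemma \ref{algebra} to $v=\nabla_k^+u_k(y)$, multiply by $\theta_k/k$, integrate and sum. Use $\theta_k\le1$, estimate $\Pi\bar\zeta\cdot v$ by \eqref{first}, and write $\zeta\cdot v=\zeta\cdot\nabla_k^-u_k+2(\zeta\cdot g_k)u_k$. The result is
\[
\sum_k\frac1k\int\theta_k|\nabla_k^+u_k|_\Sigma^2\le C\Big(\sum\|f_k\|^2+\mathcal P+\cS/M\Big).
\]
On the other hand,
\[
\int\theta_k|\nabla_k^+u_k|_\Sigma^2=\int\theta_k|\nabla u_k|_\Sigma^2+\big(\theta_k|g_k|^2-\dv(\theta_kg_k)\big)|u_k|_\Sigma^2\ge\frac18\int\theta_kN_k
\]
for large $k_0$, because $|g_k|\ge k\lambda_k/2$ and $|\dv(\theta_kg_k)|\le C\theta_kk\lambda_k^2$. With \eqref{positive} this yields $\cS\le C\sum\|f_k\|^2+C\cS/M$. We now fix $M=M(n)$ large, and \eqref{key} follows.

\emph{Step 3. Conclusion.} Put $\kappa_1=(4M^2e^{\psi^1(1/64)})^{-1}$. Let $\chi$ be a smooth function of $t(y)$, with $0\le\chi\le1$, equal to $0$ for $t\le1/(4M)$ and to $1$ for $t\ge1/(2M)$. Take $u_k=w_k\chi c_k$ for $k\ge k_0$. These functions have the required support. They decay exponentially by \eqref{size}, because $s_k=1$ for large $k$. For $k\ge k_0$,
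\[
f_k=w_k\big(\zeta\cdot\nabla(\chi c_k)+\tfrac12\Delta(\chi c_{k+1})\big).
\]
On the support of $\nabla\chi$, \eqref{psi} gives $e^{\psi_k}\le2$. Hence \eqref{rec} and \eqref{size} imply
\[
|f_k|_\Sigma\le CC_0\big(|u_k|_\Sigma+\beta_{k+1}N_{k+1}^{1/2}\big)+C'2^{-k}.
\]
Here and below $C'$ is independent of $s$ and $\eta$.

By \eqref{psiprop} and \eqref{beta}, $|u_k|_\Sigma^2+\beta_k^2N_k\le C\theta_kN_k/k^2$. Therefore
\[
\sum_{k\ge k_0}\|f_k\|^2\le CC_0^2\cS/k_0+C' .
\]
Fix $k_0$, depending on $n$ and $C_0$ only, so that the first term can be absorbed in \eqref{key}. The one remaining term is $f_{k_0-1}=\frac12w_{k_0-1}\Delta(\chi c_{k_0})$.

Given $k\ge k_0$ and $s$, take $\eta$ so small that also $s_i=s$ for all $i\le k$. Since $t\le\frac1{64}$ on $\mathcal K$, we get
\[
\int e^{2k\psi^s(t(y))}|\chi c_k|_\Sigma^2\,dy\le\cS\le C'e^{2k_0\psi^s(1/64)} .
\]
By \eqref{psi}, $\psi^s(t)/s\to e^{Mt-1}-1$ as $s\to\infty$ whenever $Mt>1$. Letting $s\to\infty$, we conclude that $c_k=0$ in $\{t>\frac1{128}\}$ as soon as
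\[
k(e^{M/128-1}-1)>k_0(e^{M/64-1}-1).
\]
This set is a neighbourhood of $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{order}]
Take $\kappa_0=\kappa_1/3$, and let $h_{k,\zeta}(x)=(\zeta\cdot x)^k/k!$. For a linear map $F$ from $\bigoplus\cH_k$ to vectors, let $F_k(\zeta)$ be the matrix $e\mapsto F[h_{k,\zeta}e]$. Its entries lie in $\cZ_k$. By Schur's lemma, $|F_k|_\Sigma$ is a constant multiple, depending on $k$, of the Hilbert--Schmidt norm of $F$ on $\cH_k$. Hence, for every operator $R$ on $\cH_k$,
\begin{equation}\label{rules}
|(F\circ R)_k|_\Sigma\le\|R\|\,|F_k|_\Sigma,\qquad(F\circ\partial_j)_{k+1}=\zeta_jF_k .
\end{equation}

Define $c(y)[h]=(TJ_yh)(y)$. By \eqref{range} this is smooth in $y$, and by hypothesis $c_k=0$ in $B^*$ for $k\ge2$. By Lemma \ref{basis}(c),
\[
(\partial^\alpha TJ_yh)(y)=(\cD^\alpha c)(y)[h],\qquad\text{where}\quad\cD_jF=\partial_{y_j}F+F\circ\partial_j-F\circ R_j .
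\]
Lemma \ref{basis}(a), interior estimates and \eqref{range} give $|(\cD^\alpha c)_k|_\Sigma\le C(2\kappa_0)^k/k!$ for $|\alpha|\le2$. Solving for the ordinary derivatives by \eqref{rules} costs at most a factor $Ck^2$, so \eqref{size} holds.

The equation $PTJ_yh=0$ says that
\[
\sum_j\cD_j^2c+\sum_jA_P^j\cD_jc+A_P^0c=0 .
\]
In its component of degree $k+1$, the terms free of $R_j$ and $A_P$ are $\Delta c_{k+1}+2\zeta\cdot\nabla c_k+(\zeta\cdot\zeta)c_{k-1}$. The last of these vanishes on $\Sigma$. All the other terms are bounded by the right side of \eqref{rec}, by \eqref{rules} and Lemma \ref{basis}(c). Thus Lemma \ref{sequence} gives a ball $Y$ centred at $0$ and an integer $m\ge1$ such that $c_k=0$ in $Y$ for $k>m$.

By Lemma \ref{basis}(b) and \eqref{range}, in $Y$ we have
\[
TW(y)=\sum_{k\le m}c(y)[h_k]=\sum_{|\alpha|\le m}C_\alpha(y)\partial^\alpha W(y)
\]
with smooth $C_\alpha$. Taking $W=J_y(h_{m,\zeta}e)$ shows that $\sum_{|\alpha|=m}C_\alpha\zeta^\alpha=c_m$ on $\Sigma$. Next take $W=J_y(h_{m+1,\zeta}e)$, evaluate $PTW=0$ at $y$, and eliminate $\Delta W$ by $QW=0$. This shows that $c_m$ satisfies \eqref{transport}.

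Suppose $m\ge2$. On each plane parallel to $\operatorname{Re}\zeta$ and $\operatorname{Im}\zeta$, applying $\bar\zeta\cdot\nabla$ turns \eqref{transport} into a system of Laplace type in two variables. So $c_m(y,\zeta)=0$ whenever this plane through $y\in Y$ meets $Y\cap B^*$. For $n=2$ this covers all $\zeta$. For $n\ge3$ it covers a nonempty open subset of the connected analytic manifold $\Sigma$, and analyticity gives the rest. Hence $c_m=0$ in $Y$, and by induction we may take $m=1$.
\end{proof}

\section{Proofs of the main theorems.}\label{proofs}

\subsection{The linear system.}

We first determine the coefficients on $\Gamma$, by the method of \cite{A,AG}.

\begin{lemma}[Uniqueness at the boundary]\label{boundary}
If $\mathcal C_1^\Gamma=\mathcal C_2^\Gamma$, then $\mu_1-\mu_2$, $b_1-b_2$ and $D_1-D_2$ vanish to infinite order on $\Gamma\cap B^0$.
\end{lemma}

\begin{proof}
Let $m\ge0$. Suppose that the three differences vanish on $\Gamma\cap B^0$ to the orders $m$, $m-1$ and $m-2$ respectively. (An order $\le0$ imposes no condition.) We show that the same holds with $m+1$ in place of $m$.

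Take the origin at a point of $\Gamma\cap B^0$, with inner normal $e_n$. The Taylor terms of the three differences of degrees $m$, $m-1$, $m-2$ have the form
\[
\mu_0\varpi_m(x_n),\qquad b_0\varpi_{m-1}(x_n),\qquad D_0\varpi_{m-2}(x_n),\qquad\text{where }\varpi_j(t)=2^{j+1}t^j/j! .
\]
Terms of negative degree are absent, and their coefficients are taken to be zero. We must show that $\mu_0$, $b_0$ and $D_0$ vanish.

\emph{Step 1. An integral inequality.} Let $U$ solve $\cL_1U=0$ in $\Omega_1$, with velocity trace supported in $\overline{B^0}$. There is a solution $\tilde U$ for the second medium with the same Cauchy data. By the open mapping theorem we can choose it with $\|\tilde U\|\le C\|U\|$, the norms being those of $H^1\times L^2$.

Let $\cL_2^tV=0$ in $\Omega_2$, and let $\chi\in C_c^\infty(B^0)$ equal $1$ on a small ball $B_\rho$. Then $\fa_1(U,\chi V)=\fa_2(\tilde U,\chi V)$ and $\fa_2(\chi(\tilde U-U),V)=0$. Hence
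\[
(\fa_1-\fa_2)(U,\chi V)=\fa_2(\tilde U-U,\chi V)-\fa_2(\chi(\tilde U-U),V).
\]
The integrands on the right cancel where $\nabla\chi=0$. Therefore
\begin{equation}\label{aless}
|(\fa_1-\fa_2)(U,\chi V)|\le C\|U\|_{\Omega_1}\|V\|_{\Omega_2\setminus B_\rho}.
\end{equation}

\emph{Step 2. Passage to a half space.} Fix $N>m$, $y'\in\R^{n-1}$ and $f,f'\in\C^n$. Let $\Delta'$ be the Laplacian in the first $n-1$ variables. Insert in \eqref{aless} the singular solutions
\[
U=(\Delta_y')^NG_1(\cdot,y)\binom f0\Big|_{y=\tau(y',-1)},\qquad V=(\Delta_y')^NG_2(y,\cdot)^T\binom{f'}0\Big|_{y=-\tau e_n}.
\]
By \eqref{greenbound} and \eqref{exterior}, the right side is $O(\tau^{1-n/2-2N})$. Multiply by $\tau^{n-2+4N-m}$, replace $x$ by $\tau x$ and let $\tau\to0$. By \eqref{greenbound}, \eqref{greenlimit} and dominated convergence,
\begin{equation}\label{half}
\int_{x_n>0}2\mu_0\varpi_m\,\eps(u):\eps(v)+\varpi_{m-1}((b_0\cdot\nabla)u)\cdot v+\varpi_{m-2}D_0u\cdot v=0,
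\end{equation}
where $u=(\Delta')^N\Phi(x'-y',x_n+1)f$ and $v=(\Delta')^N\Phi(x',x_n+1)f'$.

Take the Fourier transform in $y'$ at a frequency $\xi$ with $|\xi|=1$, and put $z=(i\xi,-1)$. For $x_n>0$ the corresponding Fourier mode of $\Phi$ is
\[
\tfrac14\big(2I+(1+x_n)z\otimes z+z\otimes e_n+e_n\otimes z\big)e^{z\cdot x}.
\]
This matrix is invertible at $x_n=0$. So its columns span the translation invariant space of fields
\[
(a+(a\cdot z)x_nz)e^{z\cdot x},\qquad a\in\C^n .
\]
Thus \eqref{half}, with integration in $x_n$ only, holds for every $u$ of this form and every $v$ of this form with $\bar z$ in place of $z$.

\emph{Step 3. The algebra.} Put $s=2x_n$ and take
\[
u=((\alpha+\gamma s)z+\gamma\bar z)e^{z\cdot x},\qquad v=((\alpha'+\gamma's)\bar z+\gamma'z)e^{\bar z\cdot x}.
\]
Let $d_1=D_0z\cdot\bar z$, $d_2=D_0z\cdot z$, $d_3=D_0\bar z\cdot\bar z$, $d_4=D_0\bar z\cdot z$ and $b_*=b_0\cdot e_n$. Using $z\cdot z=0$, $z\cdot\bar z=2$ and $2e_n=-z-\bar z$, we compute
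\begin{align*}
e^{s}\,2\eps(u):\eps(v)&=8(\alpha+\gamma(s-1))(\alpha'+\gamma'(s-1)),\\
e^{s}((b_0\cdot\nabla)u)\cdot v&=2(b_0\cdot z)\big((\alpha+\gamma s)(\alpha'+\gamma's)+\gamma\gamma'\big)+4b_*\gamma(\alpha'+\gamma's),\\
e^{s}D_0u\cdot v&=d_1(\alpha+\gamma s)(\alpha'+\gamma's)+d_2(\alpha+\gamma s)\gamma'\\
&\qquad+d_3\gamma(\alpha'+\gamma's)+d_4\gamma\gamma' .
\end{align*}
Under the probability measure $\varpi_je^{-s}dx_n$, the variable $s$ has mean and variance $j+1$. The coefficients of $\alpha\alpha'$, $\alpha\gamma'$, $\gamma\alpha'$ and $\gamma\gamma'$ in \eqref{half} therefore give, successively,
\[
8\mu_0+2b_0\cdot z+d_1=0,\qquad d_2=d_1,\qquad d_3=d_1-4b_*,\qquad d_4=3d_1-4b_* .
\]
Replacing $\xi$ by $-\xi$ interchanges $z$ and $\bar z$. So also $d_3=d_4$ and $d_2=d_4-4b_*$. It follows that $b_*=0$ and that all the $d_i$ vanish.

The first equation, for all $\xi$, now gives $\mu_0=0$ and $b_0=0$. Finally, take $u=ze^{z\cdot x}$ and $v=ae^{\bar z\cdot x}$ with $a$ orthogonal to $z$ and $\bar z$. This gives $D_0z\cdot a=0$. Hence $D_0z=0$ for all $\xi$, and $D_0=0$.
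\end{proof}

Next we carry the equality of the coefficients across a sphere.

\begin{lemma}[Continuation in the interior]\label{interior}
Under the hypotheses of Theorem \ref{kernel}, the coefficients of $\cL_1$ and $\cL_2$ agree in a neighbourhood of $0$.
\end{lemma}

\begin{proof}
\emph{Step 1. The transfer operator.} Let $Q$ be the system \eqref{Q} for the first medium. Let $P$ be the system of Laplace type satisfied by $(u,\pi)$ in the second. Take $K$ from Theorem \ref{kernel} with $\kappa=\kappa_0/4$, and with $\delta$ so small that $Q$, dilated by $\delta$, agrees on $B_3$ with a small system.

Let $\chi\in C_c^\infty(B_{3\kappa\delta})$ equal $1$ on $B_{2\kappa\delta}$. For a solution $U$ of $\cL_1U=0$ in $B_{2\delta}$ define
\[
\tilde U(y)=\int K(y,x)\,\cL_1\big(\chi(\cdot-y)U\big)(x)\,dx,\qquad y\in B_\delta .
\]
The rows of $K(y,\cdot)$ solve the transposed system. So the integral does not change if the centre of the cutoff is moved slightly, and we may keep the cutoff fixed when differentiating in $y$. It follows that $\cL_2\tilde U=0$. For $y\in\delta B^*$ we have $K=G_1$, and hence $\tilde U(y)=U(y)$.

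Given a solution $W=(w,\varphi)$ of $QW=0$ in $B_{2\delta}$, let $U$ correspond to
\begin{equation}\label{potential}
(u,\pi)=(w+\nabla\varphi,-\dv w).
\end{equation}
Let $TW=(\tilde u,\tilde\pi)$ be $\tilde U$, written in the variables of Lemma \ref{normal} for the second medium. In $\delta B^*$ we have $TW=(u,\pi)$. By interior estimates, the dilate of $T$ satisfies the hypotheses of Theorem \ref{order}. Returning to the original scale, we find that $T$ is a first order operator in a ball $Y$ centred at $0$, with symbol $c$ satisfying \eqref{transport}. Put $Y^*=Y\cap\delta B^*$.

\emph{Step 2. Reduction of the order.} Let $\zeta\in\Sigma$ and $a\cdot\zeta=0$. By \eqref{Q},
\[
(\zeta\cdot A_Q)(a,0)=\big((\zeta\cdot\ell_1')a-(a\cdot\ell_1')\zeta,\ 0\big).
\]
So the space $\{(a,0):a\cdot\zeta=0\}$ is invariant under $\zeta\cdot A_Q$. The restriction of $c$ to this space thus solves an equation of the form \eqref{transport}, and it vanishes in $Y^*$ by \eqref{potential}. As at the end of the proof of Theorem \ref{order}, it vanishes in $Y$. Hence the part of $TW$ which depends on $\nabla w$ annihilates all the matrices $a\otimes\zeta$.

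For $n=2$ these matrices span the trace free symmetric matrices. For $n\ge3$ they span all trace free matrices. Indeed, a matrix orthogonal to all of them has every $\zeta\in\Sigma$ as an eigenvector. The eigenvalue is constant since $\Sigma$ is connected, so the matrix is scalar.

If $h$ is a harmonic polynomial, then $(w-\nabla h,\varphi+h)$ solves \eqref{Q} and gives the same $(u,\pi)$, hence the same $TW$. At a given point of $Y$ we can choose $h$ so that
\[
\varphi=0,\qquad\nabla\varphi=0,\qquad w=u,\qquad\nabla w=\nabla u-\tfrac1n\pi I .
\]
Since $\dv u=0$, we conclude that in $Y$
\begin{equation}\label{zero}
\tilde u=Mu+\pi e+\omega e',\qquad\tilde\pi=a\cdot u+\alpha\pi+\gamma\omega,
\end{equation}
with smooth coefficients $M,e,e',a,\alpha,\gamma$. Here $\omega=\partial_1u_2-\partial_2u_1$ if $n=2$, and the terms in $\omega$ are absent if $n\ge3$.

\emph{Step 3. Free jets.} We claim that at any $y\in Y$ the values of $u$, $\nabla u$, $\pi$ and $\nabla\pi$ in \eqref{potential} can be prescribed freely, subject only to $\dv u=0$.

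Let $(u_k,\pi_{k-1})$ be homogeneous polynomials in $x-y$, of the indicated degrees, with $\Delta u_k=\nabla\pi_{k-1}$ and $\dv u_k=0$. Choose a homogeneous $\varphi_{k+1}$ with $\Delta\varphi_{k+1}=\pi_{k-1}$. Then $w_k=u_k-\nabla\varphi_{k+1}$ is harmonic, and Lemma \ref{basis}(a) gives a solution $(w,\varphi)$ with leading term $(w_k,0)$. Since $\Delta\varphi=-\dv w$, the Taylor term of $\varphi$ of degree $k+1$ differs from $\varphi_{k+1}$ by a harmonic polynomial. A second use of Lemma \ref{basis}(a) removes this difference. We obtain
\[
u=u_k+O(|x-y|^{k+1}),\qquad\pi=\pi_{k-1}+O(|x-y|^k).
\]
Every constant vector is the Laplacian of a divergence free quadratic field. So the cases $k=0,1,2$ prove the claim. In particular, in $Y^*$ we have $M=I$ and $e=0$.

\emph{Step 4. The velocity is preserved.} We use the identity $\dv\tilde u=0$. Let $n\ge3$. Varying $\nabla\pi$ gives $e=0$. Varying $\nabla u$ gives $M=mI$ with $m$ scalar, and varying $u$ gives $\nabla m=0$. Hence $\tilde u=u$.

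Let $n=2$, and write $v^\perp=(-v_2,v_1)$. Then \eqref{N} reads
\begin{equation}\label{plane}
\nabla\pi=\nabla^\perp\omega-\pi\ell_1+\omega(\ell_1')^\perp+H_1u .
\end{equation}
We may thus take $\nabla\omega$ as a free variable in place of $\nabla\pi$. Varying it gives $e'=e^\perp$. Varying the symmetric part of $\nabla u$ gives $Mu=mu+m'u^\perp$ with scalars $m,m'$. The coefficients of $\pi$, $\omega$ and $u$ in $\dv\tilde u$ now give
\[
\dv e=e\cdot\ell_1,\qquad\dv e^\perp=m'-e\cdot(\ell_1')^\perp,\qquad\nabla m-\nabla^\perp m'=-H_1^Te .
\]
This is a linear homogeneous system for $(e,m-1,m')$, whose principal part consists of two Cauchy--Riemann systems. One differentiation turns it into a system of Laplace type. The unknowns vanish in $Y^*$, hence in $Y$. So again $\tilde u=u$.

\emph{Step 5. The coefficients.} Subtracting the equations \eqref{N} for the two media, we get
\[
\nabla(\tilde\pi-\pi)=\pi\ell_1-\tilde\pi\ell_2+(\nabla u-\nabla u^T)(\ell_2'-\ell_1')+(H_2-H_1)u .
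\]
Where $u$, $\nabla u$ and $\pi$ vanish, this and \eqref{zero} give $(\alpha-1)\nabla\pi+\gamma\nabla\omega=0$. If $n=2$, then $\nabla\pi=\nabla^\perp\omega$ at such a point, by \eqref{plane}. Hence $\alpha=1$ and $\gamma=0$ in $Y$.

Next let $u=0$ and $\pi=0$ at a point, with $\nabla u$ symmetric and trace free. This gives $(\nabla u)a=0$, so $a=0$. Thus $\tilde\pi=\pi$.

Varying $\pi$, $\nabla u$ and $u$ now gives $\ell_1=\ell_2$, $\ell_1'=\ell_2'$ and $H_1=H_2$ in $Y$. The first equality makes $\mu_1/\mu_2$ constant, and the constant is $1$ in $Y^*$. The other two then give $b_1=b_2$ and $D_1=D_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{boundary} we can repeat the construction of subsection \ref{augmented} with extensions which agree in $E_0$.

Let $F$ be a test field supported in $E_0$, and let $U=(\cL_1+\cR)^{-1}F$. Let $\tilde U$ be a solution in $\Omega_2$ with the same Cauchy data as $U|_{\Omega_1}$. Take $\chi\in C_c^\infty(\mathcal B)$ equal to $1$ near $\overline{B^0}$. The field equal to $\tilde U$ in $\Omega_2$ and to $U$ in $E_0$ is the sum of $\chi U$ and of the zero extension of $(\tilde U-\chi U)|_{\Omega_2}$. So it belongs to $\mathcal X_2$. Since the tractions agree, it equals $(\cL_2+\cR)^{-1}F$. Hence $G_1=G_2$ on $E_0\times E_0$.

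Consider the interior of the subset of $\cO$ where the coefficients agree, and let $E$ be its component containing $E_0\setminus Z$. By unique continuation in each variable, $G_1=G_2$ on $E\times E$ off the diagonal.

Suppose that $\partial E$ meets $\cO$. Take a point of $E$ very close to a point of $\partial E\cap\cO$. The largest ball in $E$ centred there touches $\partial E$ at a point of $\cO$. By Lemma \ref{interior} the coefficients agree near that point, which therefore belongs to $E$. This is a contradiction, so $\partial E\cap\cO=\emptyset$.

We claim that $E=\widetilde\Omega_1\setminus Z$. The latter set is connected, so otherwise it contains a point $x^0\in\partial E$. Since $x^0\notin\cO$, we have $x^0\in\partial\widetilde\Omega_2$. Also $x^0\notin\mathcal B$, because the two augmented domains coincide in $\mathcal B$. So $\partial\widetilde\Omega_2$ is smooth near $x^0$.

By boundary regularity for the Dirichlet problem \cite{ADN}, for each $y\in E$ the velocity rows of $G_2(x,y)$ tend to $0$ as $x\to x^0$. Hence the velocity rows of $G_1(x^0,\cdot)$ vanish in $E$. By unique continuation they vanish in a punctured neighbourhood of $x^0$. This contradicts \eqref{greenlimit}, and the claim follows.

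By symmetry, also $E=\widetilde\Omega_2\setminus Z$. Therefore $\Omega_1=\Omega_2$, and the coefficients agree there.
\end{proof}

\subsection{The Navier--Stokes equations.}\label{nsproof}

\begin{proof}[Proof of Theorem \ref{mainNS}]
For $n\le3$ the form $\int_\Omega((u\cdot\nabla)u')\cdot v$ is bounded in the three $H^1$ norms. Write $u=u^0+\mathcal Eg+w$, where $\mathcal E$ is a bounded extension operator and $w\in H^1_0(\Omega)^n$. Since $g$ has zero flux, \eqref{NS} becomes a smooth equation for
\[
(w,p)\in H^1_0(\Omega)^n\times L^2(\Omega)/\R,
\]
with values in the product of $H^{-1}(\Omega)^n$ and the $L^2$ functions of mean zero. Its derivative at the given flow is Fredholm of index zero, as in Lemma \ref{invert}. It is injective by nondegeneracy. The implicit function theorem gives the solutions $(u^g,p^g)$, depending smoothly on $g$.

The traction acts on the trace of $v\in H^1(\Omega)^n$ by
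\[
\int_\Omega2\mu\,\eps(u^g):\eps(v)+\big((u^g\cdot\nabla)u^g+Du^g-f\big)\cdot v-p^g\dv v .
\]
So the derivative of $\Lambda^\Gamma$ at $0$ sends $g$ to the traction, modulo $\R\nu$, of the solution with boundary velocity $g$ for the medium $(\Omega,\mu,u^0,D+\nabla u^0)$.

Every solution of that linear system has zero flux, and its constant pressures produce exactly the multiples of $\nu$. After complexification, the hypothesis therefore implies that the two linearized media have the same local Cauchy data. Theorem \ref{main} gives
\[
\Omega_1=\Omega_2,\qquad\mu_1=\mu_2,\qquad u_1^0=u_2^0,\qquad D_1+\nabla u_1^0=D_2+\nabla u_2^0 .
\]
Hence $D_1=D_2$, and \eqref{NS} gives $f_1-f_2=\nabla(p_1^0-p_2^0)$. Finally, $\Lambda_1^\Gamma(0)=\Lambda_2^\Gamma(0)$ shows that $p_1^0-p_2^0$ is constant on $\Gamma$. Subtracting this constant gives $\phi$.
\end{proof}

\end{document}
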